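\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\mA}{\mathcal A}
\newcommand{\mE}{\mathcal E}
\newcommand{\mV}{\mathcal V}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\bn}{\mathbf n}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\title[Modulated projections and Widom's formula]{Modulated projections and Widom's trace formula in homogeneous media}
\author{Claude}
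\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Widom's trace formula for Schr\"odinger operators with an arbitrary bounded stationary potential, in every dimension and at almost every Fermi energy. It expresses the logarithmic term in the expected entanglement entropy of free fermions through the asymptotic velocity. For ergodic chains the coefficient is $1/3$ where the Lyapunov exponent vanishes and $0$ elsewhere. We also obtain the formula for periodic operators at every energy, and for all pairs of sets of finite perimeter. The proofs replace symbolic calculus by a modulation condition on Hilbert--Schmidt tails.
\end{abstract}

\maketitle

\section{Introduction}

When a projection with a discontinuous symbol is compressed to a region of diameter $L$, about $L^{d-1}\log L$ of its eigenvalues stay away from $0$ and $1$. Their distribution is described by Widom's trace formula, which determines the entanglement entropy of the free Fermi gas. The formula is written in terms of a Fermi surface. A quasi-periodic or random medium has in general no such surface, and the problem addressed here is to find and prove the formula for these media.

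\subsection*{Background}
Let $Q$ be a projection on $L_2(\R^d)$ or $\ell_2(\Z^d)$, let $\Lambda\subset\R^d$, and put
$$T_L:=\chi_{L\Lambda}\,Q\,\chi_{L\Lambda},\qquad U(g):=\int_0^1\frac{g(\lambda)}{\lambda(1-\lambda)}\dd\lambda .$$
If $Q=\chi_{(-\infty,E)}(H)$ and $g(\lambda)=-\lambda\log\lambda-(1-\lambda)\log(1-\lambda)$, then $\Tr g(T_L)$ is the entanglement entropy of the region $L\Lambda$ for fermions with one-particle Hamiltonian $H$ and Fermi energy $E$. In this case $U(g)=\pi^2/3$.

The following formula was conjectured by Widom \cite{Wi} after his work with Landau \cite{LW} on intervals. We write $D=-i\nabla$, and $\bn$ denotes unit normals.

\begin{thm}[Sobolev \cite{So1,So2}]\label{sobolev}
Let $\Lambda,\Omega\subset\R^d$ be bounded Lipschitz domains, piecewise $C^1$ and piecewise $C^3$ respectively, and let $Q=\chi_\Omega(D)$. For smooth $g$ with $g(0)=g(1)=0$,
\begin{equation}\label{widom}
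\lim_{L\to\infty}\frac{\Tr g(T_L)}{L^{d-1}\log L}=\frac{U(g)}{(2\pi)^{d+1}}\int_{\partial\Lambda}\int_{\partial\Omega}|\bn_x\cdot\bn_\xi|\dd S_\xi\dd S_x .
\end{equation}
\end{thm}

Gioev and Klich \cite{GK} predicted that \eqref{widom} also gives the entropy. Leschke, Sobolev and Spitzer proved this in \cite{LSS}.

\subsection*{Recent developments}
In the presence of an external field, a formula of this type is known for periodic potentials in dimension one \cite{PfS}, for compactly supported potentials \cite{MS}, and for a constant magnetic field in dimension three \cite{PfSp}. In the regime of Anderson localisation the expected entropy is $O(L^{d-1})$ \cite{PS,EPS}. For the weakly disordered dimer model there is a logarithmic lower bound at the critical energies \cite{MPS}. For diffusive metals, Potter \cite{Po} argued on physical grounds that the logarithm is absent.

For rough sets, Gioev \cite{Gi} found the order of growth. Kulikov and Dam Larsen \cite{KD} obtained asymptotics for a rough set when the other set is a finite union of boxes.

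\subsection*{Motivation}
These results leave open which property of a homogeneous medium produces the logarithm, and with what coefficient. To our knowledge the question has remained open even for periodic potentials in dimension $d\geq2$ and for general ergodic chains with absolutely continuous spectrum. The known proofs need a smooth symbol or detailed information on eigenfunctions.

A similar difficulty has been overcome for Connes' trace formula. Kalton, Lord, Potapov and Sukochev \cite{KLPS} replaced smoothness by a bound on Hilbert--Schmidt tails, called modulation. Goffeng and Usachev \cite{GU} showed how to measure such tails by any function $\varphi$ of regular variation of index $-1$. The tail bound controls the singular values, and it makes the error of a cut at one scale negligible against the sum over all scales. We apply this idea to Fermi projections. They turn out to be modulated at almost every energy, whatever the type of the spectrum.

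\subsection*{Main results}
We call $g\in C[0,1]$ \emph{admissible} if
$$|g(\lambda)|\leq C\big(\lambda(1-\lambda)\big)^\alpha\quad\text{for some }\alpha>\max\{1/2,\,1-1/d\}.$$
The entropy function is admissible.

Let $H=-\Delta+V$ act on $L_2(\R^d)$ or $\ell_2(\Z^d)$, where $V$ is a real, uniformly bounded, stationary random potential. This includes almost periodic potentials, averaged over their hull. Let $\tau$ be the trace per unit volume. The \emph{asymptotic velocity} is the time average
$$\mV_j:=\lim_{T\to\infty}\frac1T\int_0^T\e^{isH}\,i[H,x_j]\,\e^{-isH}\dd s ,$$
which always exists (see Section \ref{sec:fermi}). The \emph{ballistic flux} in the direction $v\in\R^d$ is
\begin{equation}\label{flux}
D_E(v):=\frac{\mathrm d}{\mathrm dE}\,\tau\big(|v\cdot\mV|\,\chi_{(-\infty,E)}(H)\big).
\end{equation}

\begin{thm}\label{main}
For Lebesgue almost every $E\in\R$, the projection $Q=\chi_{(-\infty,E)}(H)$ satisfies
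$$\lim_{L\to\infty}\frac{\E\Tr g(T_L)}{L^{d-1}\log L}=\frac{U(g)}{2\pi}\int_{\partial\Lambda}D_E(\bn_x)\dd S_x$$
for every bounded Lipschitz domain $\Lambda$ and every admissible $g$.
\end{thm}

Thus, at almost every energy, the expected entropy is $O(L^{d-1}\log L)$, and it has exactly this order if and only if the ballistic flux is non-zero. The dimer model \cite{MPS} shows that exceptional energies do occur. When the flux vanishes we obtain $o(L^{d-1}\log L)$, and we do not claim a strict area law.

For chains, the flux is determined by Kotani theory.

\begin{cor}\label{chain}
Let $H$ be an ergodic Schr\"odinger operator on $\ell_2(\Z)$ with bounded potential, let $\Lambda=(0,1)$, and let $\mathcal Z$ be the zero set of the Lyapunov exponent. For almost every $E$ and every admissible $g$,
$$\lim_{L\to\infty}\frac{\E\Tr g(T_L)}{\log L}=\frac{U(g)}{\pi^2}\,\chi_{\mathcal Z}(E).$$
For the entropy, the right hand side equals $\frac13\chi_{\mathcal Z}(E)$.
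\end{cor}

For periodic potentials in any dimension, Theorem \ref{periodic} removes both the expectation and the exceptional energies. The method also gives the optimal hypothesis on the sets in Theorem \ref{sobolev}.

\begin{thm}\label{perimeter}
Let $\Lambda,\Omega\subset\R^d$ have finite positive measure and let $Q=\chi_\Omega(D)$. If both sets have finite perimeter, then \eqref{widom} holds, with reduced boundaries, for every admissible $g$. Otherwise $\Tr(T_L-T_L^2)/(L^{d-1}\log L)\to\infty$.
\end{thm}

All these asymptotic formulas are deduced from Theorem \ref{general}, a trace formula for projections with regularly varying tails.

\subsection*{Organisation of the paper} $\,$

1. Section \ref{sec:prel} fixes notation for covariant operators and regular variation.

2. Section \ref{sec:mod} introduces regularly modulated projections and shows that at small scales they behave like half-spaces.

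3. Section \ref{sec:sv} turns the tail bounds into Schatten norm bounds.

4. Section \ref{sec:local} splits a trace into blocks of scales and evaluates each block. The blocks are summed in Section \ref{sec:formula}, which also proves Theorem \ref{perimeter}.

5. Section \ref{sec:fermi} verifies the modulation conditions for Fermi projections and proves Theorem \ref{main}.

6. Section \ref{sec:ex} treats ergodic chains and periodic operators.

\section{Preliminaries}\label{sec:prel}

\subsection{Covariant operators}
Let $\G$ be $\R^d$ or $\Z^d$, acting measurably on a standard probability space and preserving its measure. An essentially bounded measurable family $S=(S_\omega)$ of operators on $L_2(\G)$ is \emph{covariant} if the translate of $S_\omega$ by $x$ is $S_{x\omega}$. These families form a von Neumann algebra $\mA$ with the faithful normal semifinite trace
$$\tau(S)=\E\Tr(\chi_{[0,1)^d}S\chi_{[0,1)^d}),$$
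see \cite{LPV}. We write $\|\cdot\|_{\tau,p}$ for the norm of $L_p(\tau)$. For an arbitrary random operator we put $\|X\|_p^p:=\E\Tr|X|^p$.

A function $f$ on $\R^d$ acts as multiplication by $f(x+\theta)$. Here $\theta=0$ if $\G=\R^d$. If $\G=\Z^d$, then $\theta$ is uniformly distributed on $[0,1)^d$, independent of $\omega$, and included in $\E$. This auxiliary average is removed in Remark \ref{shift}.

Every $S\in L_2(\tau)$ has a kernel, and the finite measure
$$\nu_S(\mathrm dy):=\E|S(x,x+y)|^2\dd y$$
does not depend on $x$. This gives the first of the relations
\begin{equation}\label{hs}
\|fS\|_2=\|f\|_{L_2}\|S\|_{\tau,2},\qquad \|fSf'\|_1\leq\|f\|_{L_2}\|f'\|_{L_2}\|S\|_{\tau,1},
\end{equation}
and the second follows by polar decomposition.

Let $\gamma$ be the standard Gaussian density, in any dimension, and let $\gamma_s:=s^{-d}\gamma(\cdot/s)$ on $\R^d$. For $v\in\R^d$ and $t\geq0$ put
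$$S^v:=\e^{-iv\cdot x}S\e^{iv\cdot x},\qquad S_t:=\int S^{tv}\gamma(v)\dd v .$$
The maps $S\mapsto S^v$ are automorphisms of $\mA$ preserving $\tau$. The kernel of $S_t$ is $\e^{-t^2|x-x'|^2/2}S(x,x')$, and
\begin{equation}\label{diff}
\|S^v-S\|_{\tau,2}^2=\int|\e^{iv\cdot y}-1|^2\dd\nu_S(y).
\end{equation}

For a set $\Lambda\subset\R^d$ of finite positive measure we define
$$\mu_\Lambda(\mathrm d\eta):=(2\pi)^{-d}|\hat\chi_\Lambda(\eta)|^2\dd\eta,\qquad\varphi_\Lambda(r):=\mu_\Lambda\{|\eta|>r\}.$$

\subsection{Functions of regular variation}
The class $R_{-1}$ consists of the positive functions with $\psi(cr)/\psi(r)\to1/c$ as $r\to\infty$, for every $c>0$.

\begin{dfn}
A \emph{gauge} is a continuous decreasing function $\psi:[0,\infty)\to(0,\infty)$ in $R_{-1}$ with $\int_0^\infty\psi=\infty$.
\end{dfn}

Potter's bounds \cite[Theorem 1.5.6]{BGT} give
\begin{equation}\label{potter}
\psi(r/c)\leq C(1+c)^2\psi(r),\qquad r\geq1,\ c>0 .
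\end{equation}
The divergence of $\int\psi$ is not used in the next lemma.

\begin{lem}\label{karamata}
Let $\psi$ be a gauge and let $\nu$ be a finite measure on $\R^d$.
\begin{enumerate}
\item[(i)] If $\nu\{|y|>r\}=O(\psi(r))$, then $\int\min\{1,t^2|y|^2\}\dd\nu\leq C\psi(1/t)$ for all $t>0$.
\item[(ii)] Let $c\in[0,\infty)$. Then $\nu\{|y|>r\}/\psi(r)\to c$ as $r\to\infty$ if and only if
$$\frac1{\psi(1/t)}\int\big(1-\e^{-t^2|y|^2/2}\big)\dd\nu\to c\sqrt{\pi/2},\qquad t\to0 .$$
\end{enumerate}
\end{lem}

\begin{proof}
The integral in (i) equals $2t^2\int_0^{1/t}r\,\nu\{|y|>r\}\dd r$, so Karamata's theorem \cite[Theorem 1.5.11]{BGT} applies. For $c>0$, part (ii) is \cite[Corollary 8.1.7]{BGT} for the distribution of $|y|^2/2$. For $c=0$ it follows from the argument for (i) and the inequality
\begin{equation}\label{cheb}
\nu\{|y|>1/t\}\leq3\int\big(1-\e^{-t^2|y|^2/2}\big)\dd\nu .\qedhere
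\end{equation}
\end{proof}

For two gauges $\varphi,\psi$, the role of $L^{d-1}\log L$ is played by
$$N(L):=L^d\int_1^L\varphi(L/r)\psi(r)\frac{\mathrm dr}r .$$
Indeed, $N(L)\sim L^{d-1}\log L$ if $\varphi(r)=\psi(r)=(1+r)^{-1}$.

\begin{lem}\label{scales}
Fix $b\geq2$ and put $\epsilon_m:=L^d\varphi(L/b^m)\psi(b^m)$ for $0\leq m\leq M:=\lfloor\log_bL\rfloor$. The following hold as $L\to\infty$.
\begin{enumerate}
\item[(i)] $L^d(\varphi(L)+\psi(L))=o(N(L))$. For each $R$, the sum of the $\epsilon_m$ with $b^m\notin[R,L/R]$ is $o(N(L))$.
\item[(ii)] $\sum_m\epsilon_m\sim N(L)/\log b$.
\end{enumerate}
Moreover, $\Sigma_l:=\sum_{k=0}^l\varphi(2^{l-k})\psi(2^k)$ satisfies $\Sigma_{l+1}/\Sigma_l\to1/2$.
\end{lem}

\begin{proof}
By Fatou's lemma, $\liminf N(L)/(L^d\varphi(L))\geq\int_1^\infty\psi=\infty$. The same holds with $\varphi$ and $\psi$ exchanged. This proves (i), and shows that the range $r\notin[R,L/R]$ is negligible in the integral as well.

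In the remaining range, $\varphi(L/r)\psi(r)$ varies over each interval $[b^{m-1},b^m]$ by a factor which tends to $1$ as $R\to\infty$. This proves (ii).

Finally, passing from $\Sigma_l$ to $\Sigma_{l+1}$ multiplies the terms with $l-k$ large by nearly $1/2$. The other terms are negligible by (i) and (ii).
\end{proof}

\section{Regularly modulated projections}\label{sec:mod}

In this section we state our hypotheses on $Q$ and draw their geometric consequence. From now on $Q\in\mA$ is a projection with a uniformly bounded kernel and $\tau(Q)<\infty$.

\begin{dfn}\label{regmod}
Let $\psi$ be a gauge. We say that $Q$ is \emph{regularly $\psi$-modulated} if, as $t\to0$,
\begin{enumerate}
\item[(M1)] $\nu_Q\{|y|>1/t\}/\psi(1/t)$ has a finite limit $c_Q$;
\item[(M2)] $\|Q-Q_t\|_{\tau,1}=O(\psi(1/t))$;
\item[(M3)] $\|[Q^{tv},Q]\|_{\tau,2}^2=o(\psi(1/t))$ for every $v\in\R^d$.
\end{enumerate}
\end{dfn}

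By \eqref{diff} and Lemma \ref{karamata}, the bound $\nu_Q\{|y|>r\}=O(\psi(r))$ alone implies
\begin{equation}\label{modulus}
\|Q^v-Q^{v'}\|_{\tau,2}^2\leq C\psi(1/|v-v'|).
\end{equation}

\begin{example}\label{sets}
Let $Q=\chi_\Omega(D)$. Then $Q^v=\chi_\Omega(D+v)$ and $\nu_Q=(2\pi)^{-d}\mu_\Omega$. Condition (M3) is trivial. Since $\|Q^v-Q\|_{\tau,1}=\|Q^v-Q\|^2_{\tau,2}$, condition (M2) follows from (M1), \eqref{modulus} and \eqref{potter}. So $Q$ is regularly $\psi$-modulated exactly when $\varphi_\Omega/\psi$ has a finite limit. In the terminology of \cite{GU}, the bound $\varphi_\Omega=O(\psi)$ says that the projection onto the vector $\chi_\Omega$ is spectrally $\psi$-modulated with respect to $(1+|D|)^{-1}$.

The function $v\mapsto|\Omega\triangle(\Omega+v)|$ is subadditive and tends to $2|\Omega|$ at infinity. Hence
\begin{equation}\label{lower}
|\Omega\triangle(\Omega+v)|\geq c\min\{1,|v|\}.
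\end{equation}
If $\varphi_\Omega\in R_{-1}$, this and Lemma \ref{karamata}(i) give $\varphi_\Omega(r)\geq c/(1+r)$. So $\varphi_\Omega$ is then itself a gauge.
\end{example}

For $n\geq2$ and $v=(v_1,\dots,v_n)\in(\R^d)^n$ put
$$B(v):=\tau(Q)-\tau(Q^{v_1}\cdots Q^{v_n}).$$
For smooth sets, the next result is the first term of Roccaforte's expansion \cite{Ro}. We derive it from regular variation alone. The passage from additivity along lines to half-spaces follows the use of monotone cuts by Cheeger and Kleiner \cite{CK}.

\begin{prop}\label{halfspace}
Let $Q$ be regularly $\psi$-modulated. Then
\begin{equation}\label{dom}
|B(tv)|\leq C_n(1+|v|)^2\psi(1/t),\qquad0<t\leq1 .
\end{equation}
Every sequence $t\to0$ has a subsequence along which
\begin{equation}\label{crofton}
\frac{B(tv)}{\psi(1/t)}\to\int_{S^{d-1}}\max_i\,(v_i\cdot\bn)\dd\sigma(\bn)\quad\text{for all $n$ and $v$},
\end{equation}
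where $\sigma$ is a positive measure of mass $\pi c_Q$. Along this subsequence,
\begin{equation}\label{cosine}
\frac{\|Q^{tv}-Q\|_{\tau,2}^2}{\psi(1/t)}\to\int_{S^{d-1}}|v\cdot\bn|\dd\sigma(\bn),\qquad v\in\R^d.
\end{equation}
\end{prop}

We call any such $\sigma$ a \emph{limit measure} of $Q$.

\begin{proof}
\emph{Step 1: bounds.} Call a product of factors $Q^{v_i}$ and $1-Q^{v_i}$ \emph{mixed} if both kinds occur. Write each factor twice and read the product cyclically. There are then two disjoint pairs of adjacent factors of different kinds. Hence the trace of a mixed product is bounded by $\max_{i,j}\|Q^{v_i}-Q^{v_j}\|^2_{\tau,2}$. Since
$$B(v)=\sum_{j=2}^n\tau\big(Q^{v_1}\cdots Q^{v_{j-1}}(1-Q^{v_j})\big),$$
the bound \eqref{dom} follows from \eqref{modulus} and \eqref{potter}.

Replacing $v_1$ by $v_1'$ changes $B$ by
$$\tau\big((Q^{v_1}-Q^{v_1'})(Q^{v_2}\cdots Q^{v_n}-Q^{v_1})\big)+\tfrac12\|Q^{v_1}-Q^{v_1'}\|_{\tau,2}^2 ,$$
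and likewise for the other indices. So, for $v,v'$ in a bounded set,
\begin{equation}\label{holder}
\limsup_{t\to0}|B(tv)-B(tv')|/\psi(1/t)\leq C|v-v'|^{1/2}.
\end{equation}
It therefore suffices to prove \eqref{crofton} for rational $v$.

\emph{Step 2: a measure on subsets of $\Q^d$.} Consider the unital $*$-algebra freely generated by projections $z_v$, $v\in\Q^d$. Let $\mathfrak J$ be the ideal generated by the differences $z_v-z_{v'}$. It is spanned by the mixed products. Define $\rho_t$ on $\mathfrak J$ by substituting $Q^{tv}$ for $z_v$, applying $\tau$, and dividing by $\psi(1/t)$. By Step 1 and a diagonal argument, $\rho_t$ converges to a positive functional $\rho$ along a subsequence.

Let $w$ be a product of projections $Q^{tv_i}$. We have
$$\tau\big([Q^{tv},Q^{tv'}]w\big)=\tau\big([Q^{tv},Q^{tv'}](w-Q^{tv})\big)=o(\psi(1/t))$$
by (M3), \eqref{modulus} and the Cauchy--Schwarz inequality. For $w=1$ the trace is zero. Thus $\rho$ vanishes on the ideal generated by the commutators.

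It follows that $\rho$ is a positive functional on the locally constant functions on $\{0,1\}^{\Q^d}$ which vanish at the two constant points. So it is a Radon measure on the space of non-empty proper subsets of $\Q^d$. It is invariant under rational translations.

\emph{Step 3: convexity.} By \eqref{holder}, the left hand side of \eqref{cosine}, which equals $2B(0,tv)/\psi(1/t)$, converges to a continuous function $\delta(v)$. For rational $v$ we have $\delta(v)=\rho\{z_0\neq z_v\}$. Hence, for rational $v$ and rational $\alpha,\beta>0$,
\begin{equation}\label{defect}
\delta(\alpha v)+\delta(\beta v)-\delta((\alpha+\beta)v)=2\rho\{z_{-\alpha v}=z_{\beta v}\neq z_0\}\geq0 .
\end{equation}
On the other hand, \eqref{diff}, Lemma \ref{karamata}(ii) and dominated convergence give
\begin{equation}\label{mean}
\int\delta(\alpha v)\gamma(v)\dd v=\sqrt{2\pi}\,c_Q\,\alpha .
\end{equation}
This is linear in $\alpha$ because $\psi$ has index $-1$. So the left hand side of \eqref{defect} has mean zero, and it vanishes identically.

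Consequently $\rho$-almost every set $X\subset\Q^d$ is convex over $\Q$, and so is its complement. Their real convex hulls are disjoint, since a solvable system of rational linear inequalities has a rational solution. Separating the hulls, we find a unique $(\bn,r)\in S^{d-1}\times\R$ with
$$\{w\in\Q^d:w\cdot\bn<r\}\subset X\subset\{w\in\Q^d:w\cdot\bn\leq r\}.$$

\emph{Step 4: conclusion.} The image of $\rho$ on $S^{d-1}\times\R$ is locally finite, because a hyperplane with $|r|\leq R$ separates two vertices of a fixed large cube. It is invariant under $(\bn,r)\mapsto(\bn,r+v\cdot\bn)$ for $v\in\Q^d$. Its conditional measures in $r$ are thus invariant under dense subgroups of $\R$, and it has the form $\sigma\otimes\mathrm dr$. For rational $v$ we get
$$\lim\frac{B(tv)}{\psi(1/t)}=\rho\big(z_{v_1}-z_{v_1}\cdots z_{v_n}\big)=\int\big(\max_i(v_i\cdot\bn)-v_1\cdot\bn\big)\dd\sigma(\bn).$$
The symmetry $B(v_1,v_2)=B(v_2,v_1)$ forces $\int\bn\dd\sigma=0$. This proves \eqref{crofton} and \eqref{cosine}, and \eqref{mean} gives the mass.
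\end{proof}

\section{Singular values of commutators}\label{sec:sv}

In this section and the next, $\varphi$ and $\psi$ are gauges, $\varphi_\Lambda/\varphi$ has a finite limit, and $Q$ is regularly $\psi$-modulated. We put
$$P:=\chi_{L\Lambda},\qquad P_s:=P*\gamma_{Ls},\qquad P_0:=P .$$
By Example \ref{sets}, applied to $\Lambda$,
\begin{equation}\label{lone}
\|P-P_s\|_{L_1}\leq CL^d\varphi(1/s).
\end{equation}
Stationarity and Plancherel's theorem give, for any finite linear combination,
\begin{multline}\label{planch}
\Big\|\sum_jc_j[P_{s_j},Q_{t_j}]\Big\|_2^2\\
=L^d\iint|\e^{i\eta\cdot y/L}-1|^2\Big|\sum_jc_j\e^{-(s_j^2|\eta|^2+t_j^2|y|^2)/2}\Big|^2\dd\mu_\Lambda(\eta)\dd\nu_Q(y).
\end{multline}
We also need a trace norm bound of Birman--Solomyak type.

\begin{lem}\label{tracenorm}
Let $f\in L_1(\R^d)$, $S\in\mA\cap L_1(\tau)$, $\ell,t>0$ and $\kappa:=(\ell t)^{-1}$. Then
$$\|[f*\gamma_\ell,S_t]\|_1\leq C\|f\|_{L_1}\|S\|_{\tau,1}\cdot\begin{cases}\kappa,&\kappa\leq1,\\ \kappa^{d/2},&\kappa\geq1.\end{cases}$$
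\end{lem}

\begin{proof}
By Minkowski's inequality we may replace $f*\gamma_\ell$ by a translate of $\gamma_\ell$. The argument is the same for all translates. With $g_z(x):=\e^{-t^2|x-z|^2}$ we have $S_t=c_dt^d\int g_zSg_z\dd z$. By \eqref{hs}, for any constants $c_z$,
$$\|[\gamma_\ell,S_t]\|_1\leq Ct^{d/2}\|S\|_{\tau,1}\int\|(\gamma_\ell-c_z)g_z\|_{L_2}\dd z .$$
If $\kappa\geq1$, take $c_z=0$. The integrand is at most $C\ell^{-d/2}(1+t|z|)^{-d-1}$. If $\kappa\leq1$, take $c_z=\gamma_\ell(z)$. By the mean value theorem, the integrand is at most $C\kappa\, t^{-d/2}\ell^{-d}(1+|z|/\ell)^{-d-1}$. Integration in $z$ gives both claims.
\end{proof}

\begin{prop}\label{schatten}
If $\max\{1,2-2/d\}<p\leq2$, then $\|[P,Q]\|_p^p=O(N(L))$.
\end{prop}

\begin{proof}
Put $P^{(0)}:=P_1$ and $P^{(j)}:=P_{2^{-j}}-P_{2^{1-j}}$ for $j\geq1$. Define $Q^{(k)}$ in the same way. Choose $l$ with $2^l\leq L<2^{l+1}$ and set
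$$X_m:=\sum_{j+k=l+m}[P^{(j)},Q^{(k)}],\qquad m\geq-l .$$
By \eqref{planch}, $[P,Q]=\sum_mX_m$ in the norm $\|\cdot\|_2$. For each $\delta>0$, Lemma \ref{scales} gives
$$L^d\Sigma_{l+m}\leq C_\delta2^{-m+\delta|m|}N(L).$$

For $k\geq1$ and $t=2^{-k}$ we have $Q^{(k)}=(Q-Q_{\sqrt3t})_t$, and similarly for $P^{(j)}$. So (M2), \eqref{lone} and Lemma \ref{tracenorm} yield
$$\|X_m\|_1\leq CL^d\Sigma_{l+m}\cdot\begin{cases}2^m,&m<0,\\2^{md/2},&m\geq0.\end{cases}$$

Let $\beta_k(y)$ be the factor by which the kernel of $Q^{(k)}$ differs from that of $Q$. These functions are non-negative and sum to $1$. Therefore the square of $\sum_{j+k=l+m}\beta_j(\eta)\beta_k(y)$ is bounded by the sum itself. Lemma \ref{karamata}(i) gives
$$\int(1+4^{-k}|y|^2)\beta_k(y)\dd\nu_Q\leq C\psi(2^k),$$
and likewise for $\mu_\Lambda$ and $\varphi$. By \eqref{planch}, $\|X_m\|_2^2\leq C\min\{1,4^m\}L^d\Sigma_{l+m}$.

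H\"older's inequality $\|X\|_p^p\leq\|X\|_1^{2-p}\|X\|_2^{2p-2}$ now shows that
$$\|X_m\|_p^p\leq C_\delta N(L)\cdot\begin{cases}2^{-|m|(p-1-\delta)},&m<0,\\2^{-m(dp/2-d+1-\delta)},&m\geq0.\end{cases}$$
For small $\delta$ the $p$-th roots are summable in $m$.
\end{proof}

\section{The trace formula in the local model}\label{sec:local}

For $n\geq2$ we study the real numbers
$$\mE_n(s,t):=\E\Tr(P_sQ_t)^n-\tau(Q_t^n)\int_{\R^d}P_s^n .$$
The traces exist by \eqref{hs}, and $\mE_n(0,0)=\E\Tr(T_L^n-T_L)$. Constants may depend on $n$.

\subsection{Cutting the range of scales}

\begin{lem}\label{quadratic}
$|\mE_n(s,t)|\leq C\|[P_s,Q_t]\|_2^2$.
\end{lem}

\begin{proof}
By polarisation of \eqref{hs}, the subtracted term is $\E\Tr(P_s^{n-1}Q_t^{n-1}\cdot Q_tP_s)$. Pass to this word from $(P_sQ_t)^{n-1}\cdot P_sQ_t$ by exchanging adjacent letters inside the two factors. Each exchange alters the trace by $\pm\E\Tr([P_s,Q_t]w)$, where the word $w$ contains both letters. The real part of this number is $\pm\frac12\E\Tr([P_s,Q_t](w-w^*))$. Finally, $\|w-w^*\|_2\leq C\|[P_s,Q_t]\|_2$.
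\end{proof}

The next lemma shows that a cut costs no more than the contribution of one scale.

\begin{lem}\label{cut}
Let $0\leq s'\leq s\leq1$, $t\leq1$ and $Lst=1$. Then
$$|\mE_n(s',0)-\mE_n(s',t)-\mE_n(s,0)|\leq C\epsilon,\qquad\epsilon:=L^d\varphi(1/s)\psi(1/t).$$
\end{lem}

\begin{proof}
Use $|\e^{i\eta\cdot y/L}-1|\leq s|\eta|\cdot t|y|$ in \eqref{planch} and apply Lemma \ref{karamata}(i). This gives $\|[P_s,Q_t]\|_2^2\leq C\epsilon$. By Lemma \ref{quadratic}, it suffices to estimate the mixed difference
$$\mE_n(s',0)-\mE_n(s',t)-\mE_n(s,0)+\mE_n(s,t).$$
Write $P_{s'}=P_s+F$ and $Q=Q_t+G$. Both $F$ and $G$ are contractions, and $\|F\|_{L_1}\|G\|_{\tau,1}\leq C\epsilon$ by \eqref{lone} and (M2). The subtracted terms contribute $\tau(Q-Q_t^n)\int(P_s^n-P_{s'}^n)=O(\epsilon)$.

The remaining terms are traces of words in $P_s,F,Q_t,G$ which contain both $F$ and $G$. By polar decomposition, write $F=F'F''$ and $G=G'G''$ with contractive factors whose squared $2$-norms are $\|F\|_{L_1}$ and $\|G\|_{\tau,1}$, respectively. Read cyclically, each word contains disjoint subwords $F''wG'$ and $G''w'F'$, where $w$ and $w'$ involve only $P_s$ and $Q_t$.

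For suitable $j,k$ we have $\|w-P_s^jQ_t^k\|_2\leq C\sqrt\epsilon$. Also $\|F''P_s^jQ_t^kG'\|_2\leq C\sqrt\epsilon$ by \eqref{hs}. Hence $\|F''wG'\|_2\leq C\sqrt\epsilon$, and in the same way $\|G''w'F'\|_2\leq C\sqrt\epsilon$. H\"older's inequality completes the proof.
\end{proof}

Fix $b\geq2$. In the notation of Lemma \ref{scales}, put $s_m:=b^m/L$ and $t_m:=b^{-m}$.

\begin{cor}\label{telescope}
There is a constant $C$, independent of $b$, such that
$$\limsup_{L\to\infty}\frac1{N(L)}\Big|\mE_n(0,0)-\sum_{m=1}^M\mE_n(s_{m-1},t_m)\Big|\leq\frac C{\log b}.$$
\end{cor}

\begin{proof}
Apply Lemma \ref{cut} to $(s',s,t)=(0,s_0,t_0)$ and to $(s_{m-1},s_m,t_m)$ for $1\leq m\leq M$. The errors add up to at most $C\sum_m\epsilon_m$. Two further terms remain, namely $\mE_n(0,1)$ and $\mE_n(s_M,0)$, where $s_M>1/b$. By Lemma \ref{quadratic}, \eqref{planch}, \eqref{modulus} and \eqref{potter}, they are $O(L^d\varphi(L))$ and $O_b(L^d\psi(L))$. Now use Lemma \ref{scales}.
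\end{proof}

\subsection{A single block}
For $y\in(\R^d)^n$ let $(Jy)_j:=\sum_{i<j}y_i$. For $\kappa\in\R$, define a Schwartz function $\Gamma^{d}_\kappa$ on $(\R^d)^n\times(\R^d)^n$ by
\begin{equation}\label{gauss}
\iint\Gamma^d_\kappa(u,v)\e^{i(u\cdot\eta+v\cdot y)}\dd u\dd v=\exp\big(-\tfrac12|\eta|^2-\tfrac12|y|^2+i\kappa\,\eta\cdot Jy\big).
\end{equation}
The local model is the one-dimensional quantity
$$e_n(\kappa):=\mathrm{Re}\iint(\Gamma^1_\kappa-\Gamma^1_0)(u,v)\,\max_iu_i\,\max_iv_i\dd u\dd v .$$
It is continuous in $\kappa$. It is even, since $\Gamma^1_{-\kappa}$ is the complex conjugate of $\Gamma^1_\kappa$.

Put $A(u):=|\Lambda|-|\bigcap_i(\Lambda-u_i)|$. This is $(2\pi)^d$ times the function $B$ for the projection $\chi_\Lambda(D)$. So Proposition \ref{halfspace} applies to $A$ with the gauge $\varphi$. We call the resulting measures the limit measures of $\Lambda$.

\begin{lem}\label{block}
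For fixed $b$ we have $\mE_n(s_{m-1},t_m)=O(\epsilon_m)$, uniformly in $L$ and $m$. Suppose that $L$ and $m$ vary so that $s_m,t_m\to0$. Then, along a subsequence and for all $n$,
$$\frac{\mE_n(s_{m-1},t_m)}{\epsilon_m}\to\frac1b\iint e_n(b\,\bn\cdot\bn')\dd\sigma(\bn)\dd\sigma'(\bn'),$$
where $\sigma$ and $\sigma'$ are limit measures of $\Lambda$ and $Q$.
\end{lem}

\begin{proof}
We first show that for $s,t>0$ and $\kappa=(Lst)^{-1}$,
\begin{equation}\label{exact}
\mE_n(s,t)=L^d\iint(\Gamma^d_\kappa-\Gamma^d_0)(u,v)\,A(su)B(tv)\dd u\dd v .
\end{equation}
Let $x_{n+1}=x_1$ and $y_i=x_{i+1}-x_i$. By stationarity, $\E\prod_iQ(x_i,x_{i+1})$ is a bounded function $q(y)$ on $Y=\{y\in\G^n:\sum y_i=0\}$. We write the trace as an integral of kernels and shift the Gaussians which define $P_s$. This gives
$$\E\Tr(P_sQ_t)^n=L^d\int\big(|\Lambda|-A(su)\big)\int_Yq(y)\,\e^{-|ty|^2/2}\gamma(u-\kappa tJy)\dd y\dd u ,$$
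where $\mathrm dy=\mathrm dy_1\cdots\mathrm dy_{n-1}$.

For every Schwartz function $k$,
$$\int_Yq(y)\int k(v)\e^{itv\cdot y}\dd v\dd y=\int k(v)\big(\tau(Q)-B(tv)\big)\dd v .$$
This holds for tensor products by multiplying kernels, and in general by density. By \eqref{gauss}, the choice $k=\Gamma^d_\kappa(u,\cdot)$ makes the inner integral equal to $\e^{-|ty|^2/2}\gamma(u-\kappa tJy)$. Thus
$$\E\Tr(P_sQ_t)^n=L^d\iint\Gamma^d_\kappa(u,v)\big(|\Lambda|-A(su)\big)\big(\tau(Q)-B(tv)\big)\dd u\dd v .$$
The same expression with $\Gamma^d_0(u,v)=\gamma(u)\gamma(v)$ equals $\tau(Q_t^n)\int P_s^n$. Both marginals of $\Gamma^d_\kappa-\Gamma^d_0$ vanish, and \eqref{exact} follows.

Now take $(s,t)=(s_{m-1},t_m)$, so that $\kappa=b$. The uniform bound follows from \eqref{dom}. For the limit, use \eqref{crofton}, dominated convergence and $\varphi(1/s_{m-1})/\varphi(1/s_m)\to1/b$. By \eqref{gauss}, the image of $\Gamma^d_\kappa$ under $(u_i,v_i)\mapsto(u_i\cdot\bn,v_i\cdot\bn')$ is $\Gamma^1_{\kappa\,\bn\cdot\bn'}$. Taking real parts gives the claim.
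\end{proof}

To evaluate $e_n$ we use the theorem of Landau and Widom \cite{LW}. It states that for $d=1$ and $\Lambda=\Omega=[0,1]$,
$$\Tr(T_L-T_L^n)\sim\pi^{-2}h_n\log L,\qquad h_n:=U(\lambda-\lambda^n).$$

\begin{lem}\label{calibrate}
Uniformly in $b\geq2$ and $|c|\leq1$,
$$\frac{e_n(bc)}b=-\frac{h_n}{2\pi}|c|\log b+O(1).$$
\end{lem}

\begin{proof}
Take $d=1$, $\Lambda=[0,1]$, $Q=\chi_{[0,1]}(D)$ and $\varphi(r)=\psi(r)=(1+r)^{-1}$. For small $u$ we have $A(u)=\max u_i-\min u_i$. So $\sigma=\delta_1+\delta_{-1}$ and $\sigma'=\sigma/2\pi$. Corollary \ref{telescope} and Lemmas \ref{block} and \ref{scales} give
$$\Big|\frac{h_n}{\pi^2}+\frac{2e_n(b)}{\pi b\log b}\Big|\leq\frac C{\log b}.$$
This is the case $c=1$. If $b|c|\geq2$, apply it to $b|c|$ and note that $|c|\log|c|$ is bounded. If $b|c|\leq2$, both $e_n(bc)/b$ and $|c|\log b$ are bounded.
\end{proof}

\section{Widom's formula for modulated projections}\label{sec:formula}

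We now sum the blocks.

\begin{thm}\label{general}
Let $\varphi,\psi$ be gauges. Assume that $\varphi_\Lambda/\varphi$ has a finite limit and that $Q$ is regularly $\psi$-modulated. For every admissible $g$,
\begin{equation}\label{ratio}
\E\Tr g(T_L)=U(g)\,\E\Tr(T_L-T_L^2)+o(N(L)).
\end{equation}
Let $I_-$ and $I_+$ be the infimum and supremum of $\iint|\bn\cdot\bn'|\dd\sigma\dd\sigma'$ over the limit measures of $\Lambda$ and $Q$. Then all limit points of $2\pi\,\E\Tr(T_L-T_L^2)/N(L)$ lie in $[I_-,I_+]$.
\end{thm}

\begin{proof}
Fix $n$ and $b$. The limit measures have fixed masses. By Lemmas \ref{block} and \ref{calibrate} and a subsequence argument, there is an $R$ with the following property. Whenever $R\leq b^m\leq L/R$, some $I_{m,L}\in[I_-,I_+]$ satisfies
$$\Big|\frac{\mE_j(s_{m-1},t_m)}{\epsilon_m}+\frac{h_j}{2\pi}I_{m,L}\log b\Big|\leq C,\qquad j\in\{2,n\},$$
with $C$ independent of $b$. The other blocks contribute $o(N(L))$. By Corollary \ref{telescope} and Lemma \ref{scales}, the mean $I_L\in[I_-,I_+]$ of the $I_{m,L}$ with weights $\epsilon_m$ satisfies
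$$\limsup_{L\to\infty}\Big|\frac{\E\Tr(T_L-T_L^j)}{N(L)}-\frac{h_j}{2\pi}I_L\Big|\leq\frac C{\log b},\qquad j\in\{2,n\}.$$
Let $b\to\infty$ and note that $h_2=1$. We obtain the last assertion, and \eqref{ratio} for all polynomials vanishing at $0$ and $1$.

Let $g$ be admissible with exponent $\alpha$. Choose $p<\min\{2,2\alpha\}$ as in Proposition \ref{schatten}. The operator $|[P,Q]|^2$ commutes with $P$, and its part in the range of $P$ is $T_L-T_L^2$. Hence
\begin{equation}\label{tight}
\E\Tr(T_L-T_L^2)^{p/2}=O(N(L)).
\end{equation}
For every $\delta>0$ there is a polynomial $g_\delta$, vanishing at $0$ and $1$, with $|g-g_\delta|\leq\delta(\lambda(1-\lambda))^{p/2}$. To find it, cut $g$ off near the endpoints and apply the Weierstrass theorem to the quotient by $\lambda(1-\lambda)$. Since $|U(g-g_\delta)|\leq C\delta$, the bound \eqref{tight} extends \eqref{ratio} to $g$.
\end{proof}

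\begin{rem}\label{shift}
The theorem remains true when $P$ is replaced by a random projection $P'$ with $\|(P-P')Q\|_1=o(N(L))$. Indeed, $\|PQP-P'QP'\|_1$ and $\|[P-P',Q]\|_p^p$ are then $o(N(L))$, so the polynomial asymptotics and \eqref{tight} persist. If $\G=\Z^d$ and $\Lambda$ is a bounded Lipschitz domain, setting $\theta=0$ changes $P$ at $O(L^{d-1})$ sites. So the average over $\theta$ may be dropped when $N(L)\sim L^{d-1}\log L$.
\end{rem}

If $\Lambda$ has finite perimeter and reduced boundary $\partial^*\Lambda$, then
\begin{equation}\label{covariogram}
\sup_{s>0}\frac{|\Lambda\triangle(\Lambda+su)|}s=\lim_{s\to0}\frac{|\Lambda\triangle(\Lambda+su)|}s=\int_{\partial^*\Lambda}|u\cdot\bn_x|\dd S_x ,
\end{equation}
see \cite{Ga}.

\begin{cor}\label{criterion}
Let $\Lambda$ have finite measure and finite perimeter. Suppose that $Q$ satisfies {\rm(M2)} and {\rm(M3)} with $\psi(r)=(1+r)^{-1}$, and that
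$$D_Q(v):=\lim_{t\to0}t^{-1}\|Q^{tv}-Q\|_{\tau,2}^2$$
exists for every $v$. Then, for every admissible $g$,
$$\lim_{L\to\infty}\frac{\E\Tr g(T_L)}{L^{d-1}\log L}=\frac{U(g)}{2\pi}\int_{\partial^*\Lambda}D_Q(\bn_x)\dd S_x .$$
\end{cor}

\begin{proof}
We have $\int(1-\e^{-t^2|y|^2/2})\dd\nu_Q=\tau(Q(Q-Q_t))=O(t)$. So \eqref{cheb} gives \eqref{modulus}. Dominated convergence and Lemma \ref{karamata}(ii) now give (M1). In the same way, \eqref{covariogram} shows that $r\varphi_\Lambda(r)$ converges. By \eqref{cosine} and \eqref{covariogram}, all limit measures satisfy
$$\iint|\bn\cdot\bn'|\dd\sigma\dd\sigma'=\int_{\partial^*\Lambda}\int|\bn_x\cdot\bn'|\dd\sigma'(\bn')\dd S_x=\int_{\partial^*\Lambda}D_Q(\bn_x)\dd S_x .$$
Apply Theorem \ref{general}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{perimeter}]
The first assertion follows from Corollary \ref{criterion}, Example \ref{sets} and \eqref{covariogram} for $\Omega$.

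For the second, suppose that along some sequence $L\to\infty$,
\begin{equation}\label{var}
2\Tr(T_L-T_L^2)=L^d\int|\Lambda\triangle(\Lambda+y/L)|\dd\nu_Q(y)\leq C_0L^{d-1}\log L .
\end{equation}
By \eqref{planch} this quantity is symmetric in $\Lambda$ and $\Omega$. So it suffices to show that $\Lambda$ has finite perimeter.

Fix $s>0$ and let $a:=\chi_\Lambda*\gamma_s$. The function $u\mapsto\|u\cdot\nabla a\|_{L_1}$ is a norm. Let $m_s$ be its maximum on the unit sphere. There is a unit vector $w$ such that this norm is at least $m_s|w\cdot u|$. By Taylor's formula, there is a $\delta\in(0,1)$ with
$$|\Lambda\triangle(\Lambda+u)|\geq\|a(\cdot+u)-a\|_{L_1}\geq\tfrac12m_s|w\cdot u|,\qquad|u|\leq\delta .$$
By \eqref{var} and \eqref{lower} for $\Lambda$, we have $\nu_Q\{|y|>\delta L\}=O(L^{-1}\log L)$. So \eqref{lower} for $\Omega$ gives, for large $L$ in the sequence,
$$\int_{|y|\leq\delta L}|\e^{itw\cdot y}-1|^2\dd\nu_Q\geq ct,\qquad L^{-1/2}\leq t\leq1,$$
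where $c>0$ depends only on $\Omega$. Integrating against $t^{-2}\mathrm dt$, we get
$$\pi\int_{|y|\leq\delta L}|w\cdot y|\dd\nu_Q\geq\tfrac c2\log L .$$
Comparison with \eqref{var} yields $m_s\leq4\pi C_0/c$ for every $s$. Hence $\chi_\Lambda$ has bounded variation.
\end{proof}

\begin{example}
For $d\geq2$, the exponent $1-1/d$ cannot be lowered in Theorem \ref{perimeter}. Take $\Omega=[-\pi,\pi]^d$, $L_k=2^k$ and $\delta_k=(k^2L_k)^{-1/(d-1)}$. Let $\Lambda$ be the union of the cubes $L_k^{-1}(j+[0,\delta_k]^d)$, where $j\in\{0,\dots,L_k-1\}^d$ and $k\geq k_0$. It has finite perimeter, and $|\Lambda|\leq1/4$ for large $k_0$.

Let $L=L_k$. On the span of the indicator functions of the cubes $j+[0,\delta_k]^d$, the quadratic form of $T_L$ is at least $c\delta_k^d$, because the exponentials $\e^{ij\cdot\xi}$ are orthogonal on $\Omega$. Since $\Tr T_L\leq L^d/4$, at least $L^d/2$ eigenvalues lie in $[c\delta_k^d,1/2]$. Thus $\Tr(T_L-T_L^2)^\alpha\geq cL^d\delta_k^{d\alpha}$. If $\alpha<1-1/d$, this exceeds $L^{d-1}$ by a power of $L$.
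\end{example}

\section{Fermi projections of stationary operators}\label{sec:fermi}

In this section $H=-\Delta+V$ is as in Theorem \ref{main}. We verify the hypotheses of Corollary \ref{criterion} at almost every energy.

\subsection{Setup}
It is convenient to work with the bounded operator $K:=\e^{-H}$. The kernel of $\e^{-H/2}$ is bounded by $C\e^{-|x-x'|}$, by the Feynman--Kac formula or, on the lattice, by the exponential series. So $v\mapsto(\e^{-H/2})^v$ is smooth in $\mA$, by Schur's test, and in $L_2(\tau)$. Consequently $v\mapsto K^v$ is smooth in $\mA\cap L_1(\tau)$, with bounded derivatives. In both norms,
\begin{equation}\label{taylor}
K^v-K=O(|v|),\qquad K^v=K+v\cdot W+O(|v|^2),\qquad W_j:=i[K,x_j].
\end{equation}

By the mean ergodic theorem, the time averages of $\e^{isH}S\e^{-isH}$ converge in $L_2(\tau)$ for every $S\in L_2(\tau)$. The limit $\langle S\rangle$ is the orthogonal projection of $S$ onto the elements commuting with $H$. The compression of $i[H,x_j]$ to a bounded energy interval lies in $\mA\cap L_2(\tau)$. This defines $\mV_j$ on every such interval. By Duhamel's formula, $\langle W_j\rangle=-K\mV_j$.

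Put $\lambda:=\e^{-E}$, so that $Q=\chi_{(\lambda,\infty)}(K)$. We have $\tau(Q)<\infty$, and the kernel of $Q=K(K^{-2}Q)K$ is bounded. The measure $I\mapsto\tau(\chi_I(K))$ has a finite derivative at almost every $\lambda>0$. At such a point,
\begin{equation}\label{dos}
\tau\big(\chi_{[\lambda-y,\lambda+y]}(K)\big)\leq Cy,\qquad0<y\leq\lambda/2 .
\end{equation}
The same bound holds for every $K^v$, since $S\mapsto S^v$ preserves $\tau$.

\subsection{The tail bound}

\begin{prop}\label{fermimod}
If \eqref{dos} holds, then $\|Q-Q_t\|_{\tau,1}=O(t)$.
\end{prop}

\begin{proof}
For $y>0$ let $R:=(K-\lambda-iy)^{-1}$, and let $\Pi:=\chi_{(\lambda/2,\infty)}(K)$. Then $\|\Pi R\|_{\tau,2}\leq Cy^{-1/2}$ by \eqref{dos}, and $\|(1-\Pi)R\|\leq Cy^{-1/2}$. Hence
$$\|XR\|_{\tau,2}+\|R^vX\|_{\tau,2}\leq Cy^{-1/2}\big(\|X\|+\|X\|_{\tau,2}\big).$$
With $X=K^v-K$, the resolvent identity reads $R^v-R=-RXR+R^vX\cdot R\cdot XR$. The last term has $L_1(\tau)$-norm at most $C|v|^2y^{-2}$. Also $\|K_t-K\|_{\tau,1}\leq Ct^2$, because the linear term in \eqref{taylor} has Gaussian mean zero. Averaging, we obtain
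\begin{equation}\label{resolvent}
\|R_t-R\|_{\tau,1}\leq Ct^2y^{-2}.
\end{equation}

Let
$$f(x):=\frac12+\frac1\pi\Big(\arctan x+\frac x{1+x^2}\Big),\qquad S:=f\Big(\frac{K-\lambda}t\Big)-f\Big(-\frac\lambda t\Big).$$
Since
$$f(x/t)=\frac12+\frac1\pi\int_t^\infty\mathrm{Re}\frac1{x-iy}\dd y+\frac t\pi\,\mathrm{Re}\frac1{x-it},$$
the estimate \eqref{resolvent} gives $\|S_t-S\|_{\tau,1}\leq Ct$.

Next, $f'(x)=\frac2\pi(1+x^2)^{-2}$ and $|f(x)-\chi_{(0,\infty)}(x)|\leq C(1+|x|)^{-3}$. So $\|\Pi(Q-S)\|_{\tau,1}\leq Ct$ by \eqref{dos}, and $|(1-\Pi)(Q-S)|\leq Ct^3K$. Therefore
$$\|Q-Q_t\|_{\tau,1}\leq2\|Q-S\|_{\tau,1}+\|S-S_t\|_{\tau,1}=O(t).\qedhere$$
\end{proof}

\subsection{Reduction to the asymptotic velocity}
Fix $v\in\R^d$ and put
$$Y:=v\cdot\langle W\rangle,\qquad Z:=v\cdot W-Y,\qquad\tilde Q(t):=\chi_{(\lambda,\infty)}(K+tY).$$
The projection $\tilde Q(t)$ commutes with $Q$. We compare it with $Q^{tv}$ by using joint spectral measures for left and right multiplication on $L_2(\tau)$, a device due to Connes \cite{Co}.

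\begin{lem}\label{adiabatic}
For almost every $\lambda$ we have $\|Q^{tv}-\tilde Q(t)\|_{\tau,2}^2=o(t)$.
\end{lem}

\begin{proof}
Let $\zeta$ be the spectral measure of the vector $Z$ for left and right multiplication by $K$. Since $\langle Z\rangle=0$, it has no mass on the diagonal. Let $\zeta_j$ be the first marginal of its restriction to $\{|k-k'|<1/j\}$. The total masses of the $\zeta_j$ tend to zero, so the derivatives $\zeta_j'(\lambda)$ decrease to zero for almost every $\lambda$. Fix such a $\lambda$ which also satisfies \eqref{dos}.

Put $A_0:=(K-\lambda)/t$. By Fatou's theorem on Poisson integrals,
\begin{align*}
\|(A_0-i)^{-1}Z(A_0-i)^{-1}\|_{\tau,2}^2&\leq Cj^2t^2+\int\frac{\mathrm d\zeta_j(k)}{1+(k-\lambda)^2/t^2}\\
&=\pi t\,\zeta_j'(\lambda)+o(t).
\end{align*}
As $j$ is arbitrary, the left hand side is $o(t)$.

Put $A_1:=(K^{tv}-\lambda)/t$ and $A_2:=A_0+Y$. By \eqref{taylor}, $A_1-A_2=Z+O(t)$ in $\mA$ and in $L_2(\tau)$. The operators $A_1-A_0$ and $A_2-A_0$ are uniformly bounded. So the resolvent identity gives
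$$\|(A_1-i)^{-1}(A_1-A_2)(A_2-i)^{-1}\|_{\tau,2}^2=o(t).$$
Let $\pi_t(\mathrm da_1,\mathrm da_2)$ be the spectral measure of the vector $A_1-A_2$ for left multiplication by $A_1$ and right multiplication by $A_2$. We have just shown that
\begin{equation}\label{box}
\pi_t([-r,r]^2)=o(t)\quad\text{for each }r .
\end{equation}
Moreover,
\begin{equation}\label{strip}
\pi_t\{|a_1|\leq r\}\leq Crt\quad\text{for all }r>0 .
\end{equation}
This follows from \eqref{dos} for $K^{tv}$ when $rt\leq\lambda/2$, and from the bound on the total mass otherwise.

The spectral measure of the vector
$$Q^{tv}-\tilde Q(t)=\chi_{(0,\infty)}(A_1)-\chi_{(0,\infty)}(A_2)$$
is carried by the set where exactly one of $a_1,a_2$ is positive. There it equals $(a_1-a_2)^{-2}\pi_t$, and $|a_1-a_2|\geq\max\{|a_1|,|a_2|\}$. Its part over $\{|a_1|\leq\delta\}$ has mass at most $\tau(\chi_{[-\delta,\delta]}(A_1))\leq C\delta t$. Hence
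$$\|Q^{tv}-\tilde Q(t)\|_{\tau,2}^2\leq C\delta t+\delta^{-2}\pi_t([-r,r]^2)+\int\frac{\mathrm d\pi_t}{\max\{r,|a_1|\}^2}.$$
The last integral is at most $Ct/r$ by \eqref{strip}. Divide by $t$, use \eqref{box}, and let $\delta\to0$ and $r\to\infty$.
\end{proof}

\begin{lem}\label{commuting}
For almost every $E$ we have $t^{-1}\|\tilde Q(t)-Q\|_{\tau,2}^2\to D_E(v)$.
\end{lem}

\begin{proof}
Let $\varrho(\mathrm dk,\mathrm dy)$ be the joint distribution of the commuting operators $K$ and $Y$ under $\tau$. Then
$$\|\tilde Q(t)-Q\|_{\tau,2}^2=\varrho\{0\leq\lambda-k<ty\}+\varrho\{ty\leq\lambda-k<0\}.$$
For almost every $\lambda$, all the measures $\varrho(\cdot\times I)$, where $I$ is an interval with rational endpoints, have finite derivatives $\varrho_I'(\lambda)$. Partition the bounded range of $y$ into such intervals, of length $\delta$, and pick $y_I\in I$. All limit points of $t^{-1}\|\tilde Q(t)-Q\|_{\tau,2}^2$ then lie within $C\delta$ of $\sum_I|y_I|\varrho_I'(\lambda)$. So does the derivative at $\lambda$ of the measure $\int|y|\varrho(\cdot,\mathrm dy)$.

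Hence the limit exists and equals this derivative. Since $|Y|=K|v\cdot\mV|$ and $|\mathrm d\lambda|=\lambda\,|\mathrm dE|$, the derivative is $D_E(v)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $E$ such that \eqref{dos} holds and Lemmas \ref{adiabatic} and \ref{commuting} apply to all $v\in\Q^d$. Proposition \ref{fermimod} gives (M2). Since $\tilde Q(t)$ commutes with $Q$, the two lemmas give (M3) and $D_Q(v)=D_E(v)$ for rational $v$.

As in the proof of Corollary \ref{criterion}, (M2) implies $\|Q^{tv}-Q^{tv'}\|^2_{\tau,2}\leq Ct|v-v'|$. By \eqref{dos}, the difference quotients in \eqref{flux} are uniformly Lipschitz in $v$. So both conclusions extend to all $v\in\R^d$. The theorem follows from Corollary \ref{criterion} and Remark \ref{shift}.
\end{proof}

\section{Examples from solid state physics}\label{sec:ex}

We compute the coefficient in two classes of models.

\subsection{Ergodic chains}
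The following computation is a form of Landauer's formula for a channel without reflection.

\begin{proof}[Proof of Corollary \ref{chain}]
By Theorem \ref{main}, it suffices to show for every interval $I$ that
\begin{equation}\label{landauer}
\tau\big(|\mV|\chi_I(H)\big)=|I\cap\mathcal Z|/\pi .
\end{equation}
Write the matrix spectral measure of the pair $\delta_0,\delta_1$ as $\rho\dd\mu$, where $\rho\geq0$ is a real $2\times2$ matrix. The singular spectrum is simple \cite{Si3}, so $\det\rho=0$ almost everywhere for the singular part of $\mu$.

By Kotani theory \cite{Si2}, almost surely the absolutely continuous part is carried by $\mathcal Z$. Moreover, for almost every $E\in\mathcal Z$, the boundary values of the Weyl solutions at $\pm\infty$ are linearly independent and can be chosen complex conjugate. Call them $u_E$ and $\bar u_E$, normalised by $2\,\mathrm{Im}(\bar u_E(0)u_E(1))=1$. The formula for the Green function shows that the absolutely continuous spectral density is $\pi^{-1}\mathrm{Re}(u_E(j)\bar u_E(k))$. Consequently
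$$\sqrt{\det\rho}\dd\mu=(2\pi)^{-1}\chi_{\mathcal Z}(E)\dd E .$$

Let $\mathsf s=\left(\begin{smallmatrix}0&-i\\i&0\end{smallmatrix}\right)$. If $S\in\mA$ commutes with $H$, then
\begin{equation}\label{current}
\tau(S\mV)=\tau(S\,i[H,x])=\E\tr\big(\mathsf s\,(S(j,k))_{j,k=0,1}\big).
\end{equation}
Suppose also that $0\leq S\leq\chi_I(H)$. Then the matrix $(S(j,k))_{j,k=0,1}$ equals $\int_I\rho^{1/2}X\rho^{1/2}\dd\mu$ with $0\leq X\leq1$. Since $\rho^{1/2}\mathsf s\rho^{1/2}=\sqrt{\det\rho}\;\mathsf s$, we get $|\tau(S\mV)|\leq|I\cap\mathcal Z|/2\pi$. The two choices $S=\chi_I(H)\chi_{(0,\infty)}(\pm\mV)$ give the inequality $\leq$ in \eqref{landauer}.

For the converse, define the kernels
$$S_+(j,k):=\frac1{2\pi}\int_{I\cap\mathcal Z}u_E(j)\bar u_E(k)\dd E,\qquad S_-(j,k):=\overline{S_+(j,k)}.$$
They are positive definite, and their sum is the absolutely continuous part of $\chi_I(H)$. They commute with $H$. They are covariant, because the Wronskian is constant. By \eqref{current}, $\tau(S_\pm\mV)=\pm|I\cap\mathcal Z|/2\pi$. Since $S_+-S_-$ is a contraction supported in the range of $\chi_I(H)$, the inequality $\geq$ follows.
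\end{proof}

\subsection{Periodic operators}
Let $V$ be a bounded real function on $\R^d$, periodic with respect to a lattice $\mathcal L$. Let $\mathbb B$ be the Brillouin torus, let $H(k)=(D+k)^2+V$ act on $L_2(\R^d/\mathcal L)$, and put $\Pi(k):=\chi_{(-\infty,E)}(H(k))$.

We show below that $\Pi$ has locally bounded variation. Its jump set $\mathcal F\subset\mathbb B$ is the Fermi surface, and we give it the multiplicity $m(k):=\tr(\Pi^+(k)-\Pi^-(k))^2$. Where $E$ is a simple eigenvalue with non-zero gradient, $\mathcal F$ is the usual level surface and $m=1$. No such non-degeneracy is assumed.

\begin{thm}\label{periodic}
For every $E\in\R$, every bounded Lipschitz domain $\Lambda$ and every admissible $g$, the projection $Q=\chi_{(-\infty,E)}(H)$ satisfies
$$\lim_{L\to\infty}\frac{\Tr g(T_L)}{L^{d-1}\log L}=\frac{U(g)}{(2\pi)^{d+1}}\int_{\partial\Lambda}\int_{\mathcal F}m(k)\,|\bn_x\cdot\bn_k|\dd S_k\dd S_x .$$
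\end{thm}

\begin{proof}
The translates of $Q$ form a covariant family over $\R^d/\mathcal L$. The Bloch fibres of $Q^v$ are $\Pi(k+v)$, and $\tau=(2\pi)^{-d}\int_{\mathbb B}\tr(\cdot)\dd k$.

Near a given $k_0$, choose $E'>E$ outside the spectrum of $H(k_0)$. On a small closed cube about $k_0$, the range of $\chi_{(-\infty,E')}(H(k))$ has a real analytic orthonormal frame. In this frame, $\Pi(k)=\chi_{(-\infty,E)}(\mathsf M(k))$ for an analytic Hermitian matrix $\mathsf M(k)$.

The map $\mathsf M\mapsto\chi_{(-\infty,E)}(\mathsf M)$ is semialgebraic. So the real and imaginary parts of the entries of $\Pi$ are bounded and globally subanalytic. By the monotonicity and uniform finiteness theorems \cite{DM}, they have a uniformly bounded number of monotone pieces on all segments in the cube. By compactness, $\Pi$ has uniformly bounded variation, in trace norm, on all segments of length one. Hence $\|Q^v-Q\|_{\tau,1}\leq C|v|$, which gives (M2).

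By Rellich's theorem, the eigenvalues and eigenvectors of $\mathsf M$ can be chosen analytic along any line. So $\Pi$ is piecewise analytic on the line, and its one-sided limits at each jump commute. Let $|v|=1$, and integrate against a continuous cut-off function along a line parallel to $v$. As $t\to0$, the integral of $t^{-1}\tr|[\Pi(k+tv),\Pi(k)]|^2$ tends to zero. The integral of $t^{-1}\tr(\Pi(k+tv)-\Pi(k))^2$ tends to the weighted sum of $\tr(\Pi^+-\Pi^-)^2$ over the jumps. Both are dominated by the variation.

We now integrate over the lines. The slicing theorem \cite[Theorem 3.108]{AFP} and the area formula give (M3) and
$$D_Q(v)=(2\pi)^{-d}\int_{\mathcal F}m(k)\,|v\cdot\bn_k|\dd S_k .$$
Corollary \ref{criterion} proves the formula on average over the translates of $Q$.

To remove the average, let $P'$ be $P$ translated by the same bounded vector as $Q$. Then $P'QP'$ is unitarily equivalent to the original $T_L$. The function $P-P'$ is supported in $O(L^{d-1})$ lattice cells, and $\chi_{\rm cell}Q$ is of trace class \cite[Section B.9]{Si1}. So Remark \ref{shift} applies.
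\end{proof}

\end{document}
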